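\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\Hmg}{H^0_{\mathrm{mg}}}
\newcommand{\Rmg}{R_{\mathrm{mg}}}

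\title[Canonical rings in finite volume]{Finite generation of the canonical ring for manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a complete Hodge manifold of finite volume with Ricci curvature bounded below, the pluricanonical forms of moderate growth form the log canonical ring of a projective pair. Hence they form a finitely generated ring. We deduce that a complete K\"ahler manifold of finite volume with bounded negative Ricci curvature is quasi-projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the canonical ring remains finitely generated when compactness is replaced by completeness, finite volume and a lower bound on the Ricci curvature.

\begin{theorem}\label{t_main}
Let $(X,\omega)$ be a complete K\"ahler manifold of finite volume with Ricci curvature bounded below, and assume that the cohomology class of $\omega$ is integral. Let $\Delta$ be a moderate boundary on $X$, for instance $\Delta=0$.

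Then the ring $\Rmg(X,K_X+\Delta)$ of log pluricanonical forms of moderate growth is finitely generated.
\end{theorem}

When $\Delta=0$, this ring is spanned by the holomorphic pluricanonical forms whose pointwise norm grows at most exponentially with the distance from a fixed point. This is the usual growth condition for automorphic forms. Moderate boundaries are a non-compact analogue of klt boundaries, see Definition \ref{d_ring}. Nothing is assumed about the sectional curvature, the injectivity radius or the topology of $X$, and no compactification is given.

If $X$ is compact, then it is projective, the growth condition is empty, and every simple normal crossing $\Q$-divisor with $\lfloor\Delta\rfloor=0$ is a moderate boundary. So the compact case of Theorem \ref{t_main} is the theorem of \cite{BCHM10,HM10}, which Cascini and Lazi\'c proved without the Minimal Model Program in \cite[Theorem 1.1]{CL12}. That theorem has since been extended to compact K\"ahler manifolds \cite{Fuj15} and to projective log canonical pairs. The log canonical case is due to Fujino in dimension four \cite{Fuj10}. In every dimension it follows from the existence of good minimal models, proved in a recent preprint of OpenAI \cite{Ope26} and again by Hu, Ji and Liu \cite{HJL26}.

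Theorem \ref{t_main} contains the projective log canonical case, which corresponds to metrics of Poincar\'e type (Example \ref{e_poincare}). It also contains the finite generation of the ring of automorphic forms of canonical weights on a smooth arithmetic quotient of a bounded symmetric domain \cite{BB66}. Already for curves, it fails if the volume is infinite, or if the curvature is allowed to tend to $-\infty$, however slowly (Example \ref{e_sharp}).

We derive Theorem \ref{t_main} from the following algebraisation theorem. A Hermitian line bundle is called \emph{admissible} if its curvature is bounded above by a multiple of $\omega$.

\begin{theorema}\label{t_alg}
Let $(X,\omega)$ be a complete K\"ahler manifold of dimension $n$ and finite volume with Ricci curvature bounded below, and let $\Delta$ be a moderate boundary. Assume that the sections of moderate growth of some admissible line bundle define a meromorphic map of rank $n$.

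Then there exist a smooth projective variety $Y$, a simple normal crossing $\Q$-divisor $\Theta$ on $Y$ with coefficients in $[0,1]$, and a meromorphic map $f\colon X\dashrightarrow Y$ such that:
\begin{enumerate}[(i)]
\item $f$ maps the complement of a hypersurface biholomorphically onto an open subset of full measure;
\item $f^*\colon R(Y,K_Y+\Theta)\longrightarrow\Rmg(X,K_X+\Delta)$ is an isomorphism.
\end{enumerate}
\end{theorema}

The assumption on sections holds if $[\omega]$ is integral. It also holds, with no condition on $[\omega]$, if $(X,\Delta)$ is of general type, in the sense that some graded piece of $\Rmg(X,K_X+\Delta)$ defines a map of rank $n$. When the Ricci curvature is negative, finite generation yields a compactification.

\begin{theorema}\label{t_comp}
Let $(X,\omega)$ be a complete K\"ahler manifold of finite volume such that $-C\omega\le\Ric\omega<0$ for some constant $C$.

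Then $X$ is quasi-projective. More precisely, there is a reduced divisor $D_Z$ on $Z=\Proj\Rmg(X,K_X)$ such that $(Z,D_Z)$ is log canonical, $K_Z+D_Z$ is ample, and $X$ is biholomorphic to $Z_{\mathrm{reg}}\setminus D_Z$.
\end{theorema}

In particular, every complete K\"ahler--Einstein manifold with negative Einstein constant and finite volume is quasi-projective. The earlier results of this kind that we know assume either bounded sectional curvature \cite{SY82,MZ89,Yeu91} or pseudoconcavity \cite{NT88}. The closest is the theorem of Mok and Zhong \cite{MZ89}, for manifolds of finite topological type and bounded sectional curvature.

The proof of Theorem \ref{t_alg} uses only classical results. Theorems \ref{t_main} and \ref{t_comp} use in addition finite generation for projective log canonical pairs, and so for $n\ge5$ they depend on the preprints \cite{Ope26,HJL26}. One would like to drop the integrality of $[\omega]$ from Theorem \ref{t_main} altogether. We do not achieve this: the case of a non-compact $X$ which fails the assumption of Theorem \ref{t_alg} is left open.

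Section \ref{s_prelim} contains definitions, examples and the results that we quote.

In Section \ref{s_field} we show that the quotients of sections of moderate growth form an algebraic function field. The scheme of B\'ezout estimates, Siegel's counting argument and $L^2$ estimates is that of \cite{MZ89}. Our integration by parts needs only Lipschitz cut-off functions, so the sectional curvature does not enter.

In Section \ref{s_sobolev} we transport the distance function of $X$ to a projective model of this field, and prove that it lies in $W^{1,2}$. Trudinger's inequality then forces forms of moderate growth to have logarithmic poles. The idea is related to the complex Sobolev space of Dinh and Sibony \cite{DS06} and to the exponential integrability proved in \cite{DMV23}.

In Section \ref{s_log} we prove the converse: logarithmic forms have moderate growth.

In Section \ref{s_fg} we prove Theorems \ref{t_alg} and \ref{t_main}. The divisors of $X$ may impose infinitely many conditions on a logarithmic form, and we reduce these to finitely many. A similar reduction of toroidal conditions appears in \cite[Section 5]{HMX13}. Theorem \ref{t_comp} is proved in Section \ref{s_comp}.

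\section{Preliminary results}\label{s_prelim}

\subsection{Notation and conventions}

Manifolds are connected and of positive dimension. The letter $C$ denotes a positive constant which may change from line to line, and $d\lambda$ denotes Lebesgue measure in a chart. We normalise $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and write $c_1(L)$ for the Chern form of a holomorphic line bundle with a smooth Hermitian metric. Thus
$$dd^c\log|s|^2=[\ddiv s]-c_1(L)$$
for a nonzero holomorphic section $s$ of $L$. The following setup is in force throughout, except in Example \ref{e_sharp}.

\begin{setup}\label{setup}
Let $(X,\omega)$ be a complete K\"ahler manifold of dimension $n$ with $\int_X\omega^n<\infty$ and $\Ric\omega\ge-C\omega$. Let $dV$ be its volume form. Fix $x_0\in X$, let $B_R$ be the ball of radius $R$ about $x_0$, and set
$$\rho=1+\dist(x_0,\cdot).$$
For $R\ge1$, let $\chi_R\colon X\to[0,1]$ be a $\frac1R$-Lipschitz function which equals $1$ on $B_R$ and vanishes outside $B_{2R}$.
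\end{setup}

By completeness, $\rho$ is proper and $\chi_R$ has compact support. Every real Lipschitz function $u$ satisfies $du\wedge d^cu\le|\nabla u|^2\omega$ almost everywhere.

For $m\ge1$, an \emph{$m$-canonical form} is a meromorphic section $s$ of $K_X^m$. If locally $s=a\,(dz_1\wedge\dots\wedge dz_n)^m$, then
$$\mu_s=|a|^{2/m}d\lambda$$
is a measure which depends neither on the chart nor on $\omega$. We give $K_X$ the metric for which $\mu_s=|s|^{2/m}dV$. Then $c_1(K_X)=-\frac1{2\pi}\Ric\omega$.

\begin{definition}
A Hermitian line bundle $L$ is \emph{admissible} if $c_1(L)\le C\omega$ for some $C$. A holomorphic section $s$ of a Hermitian vector bundle is \emph{moderate} if $|s|\le e^{C\rho}$ for some $C$. The space of moderate sections of $L$ is denoted by $\Hmg(X,L)$. A measure $\mu$ on $X$ is \emph{moderate} if $\int_Xe^{-C\rho}\,d\mu<\infty$ for some $C$; equivalently, if for some $C$ we have $\mu(B_R)\le e^{CR}$ for all $R\ge1$.
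\end{definition}

The bundle $K_X$ is admissible, and so is a tensor product of admissible bundles.

\begin{definition}\label{d_ring}
An effective $\Q$-divisor $\Delta$ on $X$ is a \emph{moderate boundary} if there exist an integer $r\ge1$, an admissible line bundle $L_\Delta$ and a nonzero $\sigma\in\Hmg(X,L_\Delta)$ such that $\ddiv\sigma=r\Delta$ and the measure $|\sigma|^{-2/r}dV$ is moderate.

Let $R_m$ be the set consisting of $0$ and the $m$-canonical forms $s$ such that $\ddiv s+m\Delta\ge0$ and $\mu_s$ is moderate. We set
$$\Rmg(X,K_X+\Delta)=\C\oplus\bigoplus_{m\ge1}R_m.$$
\end{definition}

This is a graded ring, because $\mu_{s+s'}\le4(\mu_s+\mu_{s'})$ for forms of the same degree, and $\mu_{ss'}\le\mu_s+\mu_{s'}$ for forms of any degrees. The divisor $\Delta$ may have infinitely many components. Since $|\sigma|^{-2/r}$ is locally integrable, its coefficients lie in the finite set $\frac1r\mathbb Z\cap[0,1)$. We keep the notation $r$, $\sigma$, $L_\Delta$ and $R_m$ for the rest of the paper.

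\begin{example}\label{e_poincare}
Let $Y$ be a smooth projective variety and let $\Theta$ be a simple normal crossing $\Q$-divisor with coefficients in $[0,1]$. Let $X=Y\setminus\lfloor\Theta\rfloor$ and $\Delta=\Theta_{|X}$. Choose sections $s_i$ of small norm which define the components of $\lfloor\Theta\rfloor$, and a sufficiently positive Hodge form $\omega_Y$. Then
$$\omega=\omega_Y-\textstyle\sum dd^c\log(-\log|s_i|)$$
is a complete K\"ahler metric on $X$ of finite volume and bounded curvature, see \cite{Kob84}. Its class is integral, it dominates a multiple of $\omega_Y$, and $\rho$ is comparable to $1+\sum\log(-\log|s_i|)$. A smooth metric on $\mathcal O_Y(r\{\Theta\})$ shows that $\Delta$ is a moderate boundary.

A measure $\mu_s$ is moderate if and only if $\prod(-\log|s_i|)^{-C}\mu_s$ has finite mass for some $C$. For a form with $\ddiv s+m\Delta\ge0$, the sub-mean value inequality shows that this happens exactly when $s$ is meromorphic on $Y$, with poles of order at most $m$ along $\lfloor\Theta\rfloor$. Therefore $\Rmg(X,K_X+\Delta)=R(Y,K_Y+\Theta)$.
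\end{example}

\begin{example}\label{e_sharp}
In both examples $X$ is an open Riemann surface, so that $[\omega]=0$, and $\Delta=0$.

(i) Let $X$ be a complete hyperbolic surface of infinite area. Then $R_2$ contains the infinite-dimensional Banach space of integrable holomorphic quadratic differentials. So $\Rmg(X,K_X)$ has uncountable dimension, and is not finitely generated.

(ii) Let $X=Y\setminus\{p\}$, where $Y$ is a compact curve of genus at least two. Let $\varphi$ be a smooth convex function such that $\varphi'(x)\to\infty$ as $x\to\infty$, as slowly as we like. Give $X$ a conformal metric which near $p$ equals
$$dx^2+e^{-2\varphi(x)}d\theta^2,\qquad\text{where }z=e^{-t+i\theta}\text{ and }dt=e^{\varphi(x)}dx$$
for a coordinate $z$ centred at $p$. This metric is complete, has finite area, and its curvature near $p$ is at least $-\varphi'(x)^2$. Since $x=o(\log t)$, the elements of $R_m$ are meromorphic at $p$, as in Example \ref{e_poincare}. A pole of order at least $m$ gives $\mu_s\ge C^{-1}e^{\varphi(x)}dx\,d\theta$, which is not moderate. Hence
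$$R_m=H^0\big(Y,mK_Y+(m-1)p\big).$$
For $m\ge2$ this space contains a form with a pole of order exactly $m-1$, whereas products of forms of lower positive degrees have poles of order at most $m-2$. So $\Rmg(X,K_X)$ is not finitely generated.
\end{example}

\subsection{Comparison geometry}

We write $\Delta_\omega$ for the Laplacian.

\begin{lemma}\label{l_comparison}
\begin{enumerate}[(i)]
\item We have $\vol B(x,\frac12)\ge e^{-C\rho(x)}$ for all $x\in X$.
\item Let $A\ge0$, and let $u\ge0$ be a smooth function with $\Delta_\omega u\ge-Au$. Then for all $x\in X$,
$$u(x)^2\le\frac{C}{\vol B(x,\frac12)}\int_{B(x,1)}u^2\,dV.$$
\item There is a constant $C$ such that for all $R\ge1$ and $u\in W^{1,2}_{\mathrm{loc}}(X)$,
$$\inf_{c\in\mathbb R}\int_{B_R}|u-c|^2\,dV\le e^{CR}\int_{B_R}|\nabla u|^2\,dV.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the Bishop--Gromov inequality, as $B(x,\rho(x))\supseteq B_1$. Part (ii) is the mean value inequality of Li and Schoen \cite{LS84}, applied to the subharmonic function $u(x)e^{\sqrt A\,t}$ on $X\times\mathbb R$. Part (iii) is Buser's inequality \cite{Bus82}, see \cite[Section 5.6]{SC02}.
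\end{proof}

\begin{lemma}\label{l_pointwise}
Let $L$ be an admissible line bundle, and let $s$ be a holomorphic section of $L$ or of $\Omega^1_X\otimes L$. If the measure $|s|^qdV$ is moderate for some $q>0$, then $s$ is moderate.
\end{lemma}
\begin{proof}
The $\omega$-trace of the curvature of either bundle is bounded above. The Bochner formula therefore gives $\Delta_\omega\log(1+|s|^2)\ge-C$, and so $u=(1+|s|^2)^{q/4}$ satisfies $\Delta_\omega u\ge-Cu$. By assumption $\int_{B(x,1)}u^2dV\le e^{C\rho(x)}$. Now apply Lemma \ref{l_comparison}(i) and (ii).
\end{proof}

\begin{remark}\label{r_twist}
If $s\in R_m$, then $\sigma^ms$ is holomorphic and $|\sigma^ms|^{2/m}dV=|\sigma|^2\mu_s$ is moderate. Hence $\sigma^ms\in\Hmg(X,K_X^m\otimes L_\Delta^m)$. In particular, the assumption of Theorem \ref{t_alg} holds if some $R_m$ defines a map of rank $n$. If $\Delta=0$, we may take $\sigma=1$, and we see that $R_m=\Hmg(X,K_X^m)$.
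\end{remark}

\subsection{$L^2$ estimates}

The following is a case of \cite[Th\'eor\`eme 5.1]{Dem82}.

\begin{theorem}\label{t_demailly}
Let $L$ be a line bundle on $X$ with a singular metric whose curvature current is at least $\gamma\omega$, where $\gamma\ge0$ is a continuous function. Let $v$ be a $\bar\partial$-closed $L$-valued $(n,1)$-form with $\int_X\gamma^{-1}|v|^2dV<\infty$.

Then $v=\bar\partial u$ for some $u$ with $\int_X|u|^2dV\le C\int_X\gamma^{-1}|v|^2dV$, where $C$ depends only on $n$.
\end{theorem}

\begin{lemma}\label{l_jets}
Let $L$ be an admissible line bundle, and let $\varphi\le C\rho$ be a quasi-plurisubharmonic function with $\theta=c_1(L)+dd^c\varphi\ge0$. Let $\Sigma\subseteq X$ be a finite set near which $\varphi$ is smooth and $\theta>0$.
\begin{enumerate}[(i)]
\item For $k\gg0$, any choice of $1$-jets at the points of $\Sigma$ is realised by a section in $\Hmg(X,K_X\otimes L^k)$.
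\item If $L=K_X$, $\varphi=0$ and $\Sigma=\{x\}$, then for $k\gg0$ there are $s_k\in\Hmg(X,K_X^k)$ such that $|s_k(x)|=1$ and $\int_X|s_k|^2dV$ is bounded independently of $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be a union of small disjoint coordinate balls centred at the points of $\Sigma$. Choose $\psi\le0$ with compact support in $W$, smooth outside $\Sigma$, and equal to $(n+1)\log|z|^2$ near each centre. For $k\gg0$, the current $k\theta+dd^c\psi$ is positive on $X$ and at least $\omega$ on $W$. Let $s'$ be a smooth section of $K_X\otimes L^k$ with compact support in $W$, which is holomorphic near $\Sigma$ and has the required jets. By Theorem \ref{t_demailly} there is $u$ with $\bar\partial u=\bar\partial s'$ and
\begin{equation}\label{eq:L2}
\int_X|u|^2e^{-k\varphi-\psi}dV\le C\int_X|\bar\partial s'|^2e^{-k\varphi-\psi}dV<\infty.
\end{equation}
Near $\Sigma$ the section $u$ is holomorphic, and \eqref{eq:L2} forces it to vanish to order at least two at each point of $\Sigma$. So $s=s'-u$ is holomorphic and has the required jets. As $\int|s|^2e^{-k\varphi}dV<\infty$, it is moderate by Lemma \ref{l_pointwise}.

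For (ii), since $c_1(K_X)>0$ at $x$, we may shrink $W$ and find a holomorphic frame $e$ of $K_X$ on $W$ with $|e|\le1$ and $|e(x)|=1$. Take $s'=\xi e^{k+1}$, where $\xi$ is a fixed cut-off function equal to $1$ near $x$. Then the $L^2$ norm of $s'$ and the right side of \eqref{eq:L2} are bounded independently of $k$.
\end{proof}

\subsection{Log canonical rings}

\begin{theorem}\label{t_lc}
Let $Y$ be a smooth complex projective variety, and let $\Theta$ be a simple normal crossing $\Q$-divisor with coefficients in $[0,1]$.

Then $R(Y,K_Y+\Theta)=\bigoplus_{m\ge0}H^0(Y,\lfloor m(K_Y+\Theta)\rfloor)$ is finitely generated.
\end{theorem}
\begin{proof}
If $K_Y+\Theta$ is not pseudo-effective, the ring is $\C$. Otherwise $(Y,\Theta)$ has a good minimal model by \cite[Theorem 11.1]{Ope26} or \cite[Theorem 1.1]{HJL26}, so the ring is the section ring of a semiample $\Q$-divisor. For $\dim Y\le4$, see instead \cite{Fuj10}.
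\end{proof}

\section{Moderate meromorphic functions}\label{s_field}

In this section we construct projective models of $X$. We begin with a form of Stokes' theorem.

\begin{lemma}\label{l_stokes}
Let $T$ be a smooth closed positive $(n-1,n-1)$-form with $\int_X\omega\wedge T<\infty$. Let $v$ be a smooth function such that $0\le v\le C\rho$ and $A\omega+dd^cv\ge0$, where $A\ge0$. Then
$$\int_X(A\omega+dd^cv)\wedge T\le A\int_X\omega\wedge T.$$
\end{lemma}
\begin{proof}
Write $\chi=\chi_R$, and set
$$I=\int_X\chi^2\,dv\wedge d^cv\wedge T\qquad\text{and}\qquad I'=\int_Xd\chi\wedge d^c\chi\wedge T.$$
Then $I'\le CR^{-2}$, and $v\le CR$ on the support of $\chi$. Integration by parts and the Cauchy--Schwarz inequality give
$$I=-\int_X\chi^2v\,dd^cv\wedge T-2\int_X\chi v\,d\chi\wedge d^cv\wedge T\le CR+CR\sqrt{II'}.$$
Thus $I\le CR+C\sqrt I$, and so $I\le CR$. It follows that
$$\Big|\int_X\chi^2dd^cv\wedge T\Big|=2\,\Big|\int_X\chi\,d\chi\wedge d^cv\wedge T\Big|\le2\sqrt{II'}\le CR^{-1/2}.$$
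Let $R\to\infty$ and apply Fatou's lemma to $\chi^2(A\omega+dd^cv)\wedge T$.
\end{proof}

\begin{lemma}\label{l_bezout}
Let $L$ be a Hermitian line bundle with $c_1(L)\le A\omega$, where $A\ge0$.
\begin{enumerate}[(i)]
\item Let $t_0,\dots,t_N\in\Hmg(X,L)$ be not all zero, and let $\beta$ be the pullback of the Fubini--Study form by $(t_0:\dots:t_N)$, defined outside the common zeros of the $t_i$. Then $\int\beta^j\wedge\omega^{n-j}<\infty$ for $0\le j\le n$.
\item Every nonzero $s\in\Hmg(X,L)$ satisfies $\int_{\ddiv s}\omega^{n-1}\le A\int_X\omega^n$.
\item There is a constant $c$, independent of $L$ and $A$, such that $$\dim\Hmg(X,L)\le(cA+n)^n/n!.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $|t|^2=\sum|t_i|^2$, and for $\varepsilon>0$ set
$$v_\varepsilon=\log(1+\varepsilon^{-1}|t|^2)\qquad\text{and}\qquad\alpha_\varepsilon=A\omega+dd^cv_\varepsilon.$$
We have $dd^c\log|t|^2\ge-A\omega$, and $x\mapsto\log(1+\varepsilon^{-1}e^x)$ is convex with derivative in $[0,1]$. Hence $\alpha_\varepsilon\ge0$. Applying Lemma \ref{l_stokes} to $T=\alpha_\varepsilon^{j-1}\wedge\omega^{n-j}$, we obtain by induction on $j$ that
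\begin{equation}\label{eq:mass}
\int_X\alpha_\varepsilon^j\wedge\omega^{n-j}\le A^j\int_X\omega^n.
\end{equation}
Outside the common zeros, $\alpha_\varepsilon$ converges to $A\omega-c_1(L)+\beta\ge\beta$ as $\varepsilon\to0$, and Fatou's lemma gives (i). For a single section $s$, the forms $\alpha_\varepsilon$ converge weakly to $A\omega-c_1(L)+[\ddiv s]\ge[\ddiv s]$. So (ii) follows from \eqref{eq:mass} with $j=1$.

By Lelong's inequality, the multiplicity of a divisor at $x_0$ is at most a constant times its area in a fixed coordinate ball about $x_0$. By (ii), a nonzero moderate section of $L$ therefore vanishes to order at most $cA$ at $x_0$. Thus $\Hmg(X,L)$ injects into the space of $\lfloor cA\rfloor$-jets at $x_0$, which proves (iii).
\end{proof}

From here until the end of the proof of Theorem \ref{t_alg}, we work in the following setup.

\begin{setup}\label{setup2}
In addition to Setup \ref{setup}, fix a moderate boundary $\Delta$. Let $\K$ be the field of meromorphic functions of the form $s/s'$, where $s$ and $s'\ne0$ are moderate sections of the same admissible line bundle. Assume that there are $g_1,\dots,g_n\in\K$ with $dg_1\wedge\dots\wedge dg_n\ne0$.
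\end{setup}

By taking tensor products, finitely many elements of $\K$ can be written over a common denominator. So this is exactly the assumption of Theorem \ref{t_alg}.

\begin{lemma}\label{l_siegel}
The field $\K$ is finitely generated over $\C$, of transcendence degree $n$.
\end{lemma}
\begin{proof}
The $g_i$ are algebraically independent. Write $g_i=t_i/t_0$ with $t_i\in\Hmg(X,L)$ and $c_1(L)\le A\omega$, and fix an integer $p\ge(cA)^n$. Let $h=s/s'\in\K$, where $s,s'\in\Hmg(X,L')$ and $c_1(L')\le A'\omega$. Consider the sections
$$M(t_0,\dots,t_n)\,s^j(s')^{p-j}\in\Hmg\big(X,L^k\otimes(L')^p\big),$$
where $M$ is a monomial of degree $k$ and $0\le j\le p$. Their number is $(p+1)\binom{k+n}n$, which for $k\gg0$ exceeds $(c(kA+pA')+n)^n/n!$. By Lemma \ref{l_bezout}(iii) they are linearly dependent. So $h$ is algebraic of degree at most $p$ over $\C(g_1,\dots,g_n)$. As $p$ does not depend on $h$, the primitive element theorem gives $[\K:\C(g_1,\dots,g_n)]\le p$.
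\end{proof}

A \emph{model} is a smooth projective variety $Y$ with function field $\K$. Given a model, fix a nondegenerate embedding $Y\subseteq\PP^N$, and write its affine coordinates as $t_i/t_0$, where $t_0,\dots,t_N$ are moderate sections of an admissible line bundle $L$. We obtain a meromorphic map
$$f=(t_0:\dots:t_N)\colon X\dashrightarrow Y$$
of rank $n$, such that $f^*$ is the identity on $\K$. After renumbering, the holomorphic section
$$J=t_0^{n+1}\,d(t_1/t_0)\wedge\dots\wedge d(t_n/t_0)$$
of $K_X\otimes L^{n+1}$ is nonzero. Set $X^\circ=\{J\ne0\}$. On $X^\circ$ the sections $t_0,\dots,t_n$ have no common zero, and both $(t_0:\dots:t_n)$ and $f$ are local biholomorphisms.

An $m$-canonical form is \emph{rational} if it equals $h\,(dg_1\wedge\dots\wedge dg_n)^m$ with $h\in\K$. We regard such a form both as a form on $X$ and as a form on every model.

\begin{lemma}\label{l_model}
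The section $J$ is moderate, the map $f_{|X^\circ}$ is an open embedding, and every element of $R_m$ is rational.
\end{lemma}
\begin{proof}
Let $\varphi=\log\sum_{i=0}^n|t_i|^2$, and let $\beta$ be the pullback of the Fubini--Study form by $(t_0:\dots:t_n)$. Up to a constant factor, $|J|^2dV=e^{(n+1)\varphi}\beta^n$. So $J$ is moderate by Lemmas \ref{l_bezout}(i) and \ref{l_pointwise}.

Let $x,x'\in X^\circ$ be distinct. The current $c_1(L)+dd^c\varphi$ is positive, and it is a K\"ahler form on $X^\circ$. By Lemma \ref{l_jets}(i) there is $h\in\K$ which is holomorphic at $x$ and $x'$, with $h(x)\ne h(x')$. Suppose that $f(x)=f(x')$, and let $\iota$ and $\iota'$ be the local inverses of $f$ through $x$ and $x'$. Then $h\circ\iota$ and $h\circ\iota'$ are germs of the same rational function on $Y$, so $h(x)=h(x')$. This contradiction shows that $f_{|X^\circ}$ is injective.

Finally, if $s\in R_m$, then by Remark \ref{r_twist},
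$$\frac{s}{\big(d(t_1/t_0)\wedge\dots\wedge d(t_n/t_0)\big)^m}=\frac{t_0^{(n+1)m}\,\sigma^ms}{\sigma^mJ^m}\in\K.\qedhere$$
\end{proof}

\section{$\rho$ is a Sobolev function}\label{s_sobolev}

Let $Y$ be any model. We identify $X^\circ$ with its image in $Y$.

\begin{theorem}\label{t_sobolev}
The set $Y\setminus X^\circ$ has measure zero, and $\rho\in W^{1,2}(Y)$.
\end{theorem}
\begin{proof}
Let $\beta$ be the Fubini--Study form of $Y\subseteq\PP^N$. For a locally Lipschitz function $u$ on $X^\circ$, set
$$\mathcal E(u)=\int_{X^\circ}du\wedge d^cu\wedge\beta^{n-1}.$$
Up to a constant factor, this is the Dirichlet integral of $u$ for the metric $\beta$. If $u$ is Lipschitz on $(X,\omega)$, then Lemma \ref{l_bezout}(i) gives
\begin{equation}\label{eq:energy}
\mathcal E(u)\le\operatorname{Lip}(u)^2\int_{X^\circ}\omega\wedge\beta^{n-1}=C\operatorname{Lip}(u)^2.
\end{equation}

\noindent\emph{Step 1.} Let $u$ be a Lipschitz function on $X$ with compact support. We claim that $u_{|X^\circ}$, extended by zero, belongs to $W^{1,2}(Y)$ and has Dirichlet integral $\mathcal E(u)$.

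After scaling $J$, we may assume that $|J|<1/e$ on a relatively compact neighbourhood $W$ of $\Supp u$. On $W$ set
$$w=\log(-\log|J|)\qquad\text{and}\qquad\eta_j=\min\{1,\max\{0,j+1-w\}\}.$$
Let $\pi\colon W'\to W$ be a proper modification, isomorphic over $W\cap X^\circ$, such that $W'$ is smooth, $f\circ\pi$ is holomorphic and $\pi^*J$ has normal crossing zeros. Then $\pi^*\beta$ is a smooth form on $W'$, and $w\circ\pi$ has locally square integrable gradient. Therefore
$$\int_{\Supp u\cap X^\circ}dw\wedge d^cw\wedge\beta^{n-1}<\infty,$$
and the corresponding integral for $\eta_j$ tends to zero as $j\to\infty$. The functions $u\eta_j$ are Lipschitz with compact support in $X^\circ$, so they belong to $W^{1,2}(Y)$. By \eqref{eq:energy} and dominated convergence, $u\eta_j\to\mathbf 1_{X^\circ}u$ and $d(u\eta_j)\to\mathbf 1_{X^\circ}du$ in $L^2(Y)$. This proves the claim.

\smallskip
\noindent\emph{Step 2.} Apply Step 1 to $\chi_R$. As $R\to\infty$, the extensions converge in $L^2(Y)$ to $\mathbf 1_{X^\circ}$, and their Dirichlet integrals tend to zero by \eqref{eq:energy}. Since $Y$ is connected, $\mathbf 1_{X^\circ}$ is constant almost everywhere. So $X^\circ$ has full measure.

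Now apply Step 1 to $\max\{R-\rho,0\}$. It follows that the functions $\min\{\rho,R\}$ lie in $W^{1,2}(Y)$, and that their Dirichlet integrals are bounded independently of $R$. They are also uniformly bounded on a fixed nonempty open set. By the Poincar\'e inequality on $Y$ they are bounded in $W^{1,2}(Y)$, and hence their limit $\rho$ lies in $W^{1,2}(Y)$.
\end{proof}

\begin{corollary}\label{c_trudinger}
Let $P$ be a polydisc with centre $0$ in a chart $(z_1,\dots,z_n)$ of a model. If $\int_P|z_1|^{-2a}e^{-b\rho}d\lambda<\infty$ for some $a,b>0$, then $a\le1$.
\end{corollary}
\begin{proof}
Shrink $P$ so that it is relatively compact in the chart. By Theorem \ref{t_sobolev} and Fubini's theorem, we can fix $z_2,\dots,z_n$ so that, on the resulting $z_1$-disc, $\rho$ is of class $W^{1,2}$ and $|z_1|^{-2a}e^{-b\rho}$ is integrable. By Trudinger's inequality \cite{Tru67}, the exponential of any $W^{1,2}$ function on a disc in $\mathbb R^2$ is integrable. If $a>1$, then Young's inequality gives
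$$|z_1|^{-2}\le|z_1|^{-2a}e^{-b\rho}+e^{b\rho/(a-1)}.$$
The right side is integrable on the disc and the left side is not, a contradiction.
\end{proof}

\section{Logarithmic forms}\label{s_log}

In this section we describe the growth condition without reference to the metric. A rational $m$-canonical form is \emph{logarithmic} if it belongs to $H^0(Y,m(K_Y+D))$ for some model $Y$ and some reduced simple normal crossing divisor $D$ on $Y$. We write $\log^-x=\max\{-\log x,0\}$.

\begin{lemma}\label{l_logminus}
For every nonzero $h\in\K$, the measure $(1+\log^-|h|)^{1/2}dV$ is moderate.
\end{lemma}
\begin{proof}
We may assume that $h=s/s'$ is not constant. On $\PP^1$ consider the functions
$$F(a)=(1+\log^-|a|)^{1/4}\qquad\text{and}\qquad F_j=\min\{F,j\}.$$
We have $\int_{\PP^1}dF\wedge d^cF<\infty$, because $\int_0^\infty(1+x)^{-3/2}dx<\infty$. The fibre $h^{-1}(a)$ is contained in the divisor of $s-as'$, so its area is bounded independently of $a\in\C$ by Lemma \ref{l_bezout}(ii). Set $u_j=F_j\circ h$. Integrating along the fibres of $h$, we get
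$$\int_Xdu_j\wedge d^cu_j\wedge\omega^{n-1}=\int_{\PP^1}\Big(\int_{h^{-1}(a)}\omega^{n-1}\Big)dF_j\wedge d^cF_j\le C,$$
with $C$ independent of $j$. The function $u_j$ is bounded, and it is locally Lipschitz outside a proper analytic subset. Such a subset has zero capacity, so $u_j\in W^{1,2}_{\mathrm{loc}}(X)$.

By Lemma \ref{l_comparison}(iii) there are constants $c_{j,R}$ with $\int_{B_R}|u_j-c_{j,R}|^2dV\le e^{CR}$. The $u_j$ are uniformly bounded on a fixed nonempty open subset of $B_1$, hence $|c_{j,R}|\le e^{CR}$. As $X$ has finite volume, we conclude that $\int_{B_R}u_j^2\,dV\le e^{CR}$. Now let $j\to\infty$.
\end{proof}

\begin{lemma}\label{l_logmoderate}
Let $s$ be a logarithmic $m$-canonical form, and let $\tau$ be a moderate section of an admissible line bundle. If $\tau s$ is holomorphic on $X$, then it is moderate.
\end{lemma}
\begin{proof}
Suppose that $s\in H^0(Y,m(K_Y+D))$, where $Y\subseteq\PP^N$. Choose a homogeneous polynomial $G$, of degree $k$ say, which vanishes on $D$ but not on $Y$. Set
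$$h_i=G(t_0,\dots,t_N)/t_i^k\in\K\qquad\text{and}\qquad\Lambda=\max_i\,(1+\log^-|h_i|).$$
Near any point of $Y$, write $D=\{z_1\cdots z_l=0\}$. Some $h_i$ is regular there and divisible by $z_1\cdots z_l$, so $\Lambda\ge C^{-1}(1+\sum x_j)$, where $x_j=-\log|z_j|$. Since $l\le n$, the function $(1+\sum x_j)^{-n-1}$ is integrable on $\mathbb R_+^l$. Thus $\Lambda^{-n-1}\mu_s$ has finite mass on $Y$, and Lemma \ref{l_model} gives
$$\int_X\Lambda^{-n-1}|s|^{2/m}dV<\infty.$$
On the other hand, $\Lambda^{1/2}dV$ is moderate by Lemma \ref{l_logminus}. For $\theta=1/(2n+3)$ we have
$$|s|^{2\theta/m}=\big(\Lambda^{-n-1}|s|^{2/m}\big)^\theta\big(\Lambda^{1/2}\big)^{1-\theta}\le\Lambda^{-n-1}|s|^{2/m}+\Lambda^{1/2}.$$
Hence $|\tau s|^{2\theta/m}dV$ is moderate, and we conclude by Lemma \ref{l_pointwise}.
\end{proof}

\begin{theorem}\label{t_log}
\begin{enumerate}[(i)]
\item An element of $R_m$ has a pole of order at most $m$ along every prime divisor on every model.
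\item A nonzero $m$-canonical form $s$ belongs to $R_m$ if and only if it is logarithmic and $\ddiv s+m\Delta\ge0$ on $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $s\in R_m$. It is rational by Lemma \ref{l_model}. Suppose that it has a pole of order $am$ along a prime divisor $E$ on a model. Near a general point of $E=\{z_1=0\}$ we have $\mu_s\ge C^{-1}|z_1|^{-2a}d\lambda$. Since $\mu_s$ is moderate and $X^\circ$ has full measure, Corollary \ref{c_trudinger} gives $a\le1$. This proves (i). Applying (i) on a model where the poles of $s$ have simple normal crossings, we see that $s$ is logarithmic.

Conversely, let $s$ be logarithmic with $\ddiv s+m\Delta\ge0$. Then $\sigma^ms^r$ is holomorphic, and hence moderate by Lemma \ref{l_logmoderate}. Therefore the measure
$$\mu_s=|\sigma^ms^r|^{2/(mr)}\,|\sigma|^{-2/r}dV$$
is moderate.
\end{proof}

\section{Finite generation}\label{s_fg}

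In view of Theorem \ref{t_log}, two finiteness statements remain to be proved. First, only finitely many divisors on a model occur as poles. Second, only finitely many divisors on $X$ impose essential conditions.

Let $D$ be a reduced simple normal crossing divisor on a model $Y$. A \emph{stratum} is an irreducible component $S$ of an intersection of $l\ge1$ components of $D$. Let $z_1,\dots,z_l$ be local equations of these components at a point of $S$ lying on no other component, and complete them to coordinates. For $\nu\in\mathbb Z_{>0}^l$, the monomial valuation $v_{S,\nu}$ is the weighted order, where $z_i$ has weight $\nu_i$ for $i\le l$ and weight $0$ for $i>l$. It is evaluated on sections of a line bundle by means of a local frame. We use two standard properties:
\begin{enumerate}
\item[(V1)] on regular sections, $v_{S,\nu}\le v_{S,\nu'}$ whenever $\nu\le\nu'$ componentwise;
\item[(V2)] $v_{S,\nu}=e\cdot\ord_E$, where $e=\gcd(\nu_i)$ and $E$ is a divisor over $Y$ of log discrepancy zero for $(Y,D)$.
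\end{enumerate}

\begin{lemma}\label{l_monomial}
Let $Y$ and $D$ be as above, and let $F$ be a prime divisor on $X$. Then one of the following holds.
\begin{enumerate}[(a)]
\item For every $m$, all forms in $H^0(Y,m(K_Y+D))$ are holomorphic at a general point of $F$.
\item There are a stratum $S$ and a vector $\nu$ such that $\ord_F=v_{S,\nu}$ on $\K$. Moreover, for every $m$, each nonzero $s\in H^0(Y,m(K_Y+D))$ has order $v_{S,\nu}(s)-m$ along $F$ as a form on $X$.
\end{enumerate}
In particular, these forms have poles of order at most $m$ on $X$.
\end{lemma}
\begin{proof}
Choose a smooth point $x\in F$ at which $f$ is holomorphic, and near which $f^{-1}(D)\subseteq F$. Take coordinates $(w,w')$ at $x$ with $F=\{w=0\}$, and coordinates at $f(x)$ with $D=\{z_1\cdots z_l=0\}$. Then $f^*z_i=w^{\nu_i}u_i$ for $i\le l$, where $\nu_i\ge1$ and $u_i$ is a unit. For $i>l$ set $\nu_i=0$ and $u_i=f^*z_i$. The local generator
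$$\Omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_l}{z_l}\wedge dz_{l+1}\wedge\dots\wedge dz_n$$
of $K_Y+D$ satisfies $f^*\Omega=b\,\frac{dw}w\wedge dw'$ with $b$ holomorphic. If $b$ vanishes identically on $F$, then (a) holds.

Otherwise $l\ge1$; let $S$ be the stratum $\{z_1=\dots=z_l=0\}$. Consider the map
$$\Phi(w,w')=\big(w^{\nu_1}u_1(0,w'),\dots,w^{\nu_n}u_n(0,w')\big).$$
Then $\Phi^*\Omega=b(0,w')\frac{dw}w\wedge dw'\ne0$, so $\Phi$ has rank $n$ at a general point. Let $a$ be a nonzero holomorphic germ at $f(x)$, and let $a_p$ be its part of lowest weight $p=v_{S,\nu}(a)$. Then $a_p\circ\Phi$ is not identically zero, and it is $w^p$ times a function of $w'$. As
$$f^*a=a_p\circ\Phi+O(w^{p+1}),$$
we obtain $\ord_Ff^*a=p$. Writing $s=a\,\Omega^m$ gives (b).
\end{proof}

\begin{lemma}\label{l_bounded}
There exist a model $Y$ and a reduced simple normal crossing divisor $D$ on $Y$ such that $R_m\subseteq H^0(Y,m(K_Y+D))$ for all $m\ge1$.
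\end{lemma}
\begin{proof}
Fix a model $Y\subseteq\PP^N$, with $L$, $t_i$, $J$ and $X^\circ$ as in Section \ref{s_field}. Let $\mathcal P$ be the set of prime divisors on $Y$ along which some element of some $R_m$ has a pole. It is enough to prove that $\mathcal P$ is finite. Indeed, by Theorem \ref{t_log}(i) we may then take a log resolution of $\sum_{E\in\mathcal P}E$, and let $D$ be the sum of its strict transform and of all exceptional divisors.

Let $E_1,\dots,E_k\in\mathcal P$ be distinct. Choose a model $Y'\to Y$ on which their strict transforms $E_i'$ are smooth and disjoint. Let $\ell_1,\dots,\ell_n$ be general linear forms on $\PP^N$, and let $H$ be the pullback to $Y'$ of the divisor $\{\ell_1\cdots\ell_n=0\}$. Then $H$ is nef and big, and $D'=H+\sum E_i'$ is reduced with simple normal crossings. A general projection gives a generically finite morphism $E_i'\to\PP^{n-1}$, and pulling back a generator of $K_{\PP^{n-1}}\otimes\mathcal O(n)$ shows that $H^0(E_i',K_{E_i'}+H_{|E_i'})\ne0$. Since $H^1(Y',K_{Y'}+H)=0$ by Kawamata--Viehweg vanishing, the residue sequence yields
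\begin{equation}\label{eq:many}
h^0(Y',K_{Y'}+D')\ge k.
\end{equation}

Let $s\in H^0(Y',K_{Y'}+D')$. By Lemma \ref{l_monomial}, its poles on $X$ are simple. On $X^\circ\subseteq Y$ they lie on the $E_i$ or on the hyperplanes, and $E_i\cap X^\circ\subseteq\Supp\Delta$ by the definition of $\mathcal P$. Therefore
$$J\,\sigma\,\ell_1(t)\cdots\ell_n(t)\,s$$
is holomorphic on $X$. By Lemma \ref{l_logmoderate} it belongs to $\Hmg(X,K_X^2\otimes L^{2n+1}\otimes L_\Delta)$. This space does not depend on the $E_i$, and it is finite-dimensional by Lemma \ref{l_bezout}(iii). So \eqref{eq:many} bounds $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_alg}]
Let $Y$ and $D$ be as in Lemma \ref{l_bounded}. Let $\mathcal F$ be the set of prime divisors $F$ on $X$ which satisfy Lemma \ref{l_monomial}(b). For $F\in\mathcal F$, let $S_F$ and $\nu_F$ be the corresponding stratum and vector, and let $\delta_F$ be the coefficient of $F$ in $\Delta$. By Theorem \ref{t_log}(ii), $R_m$ consists of those $s\in H^0(Y,m(K_Y+D))$ for which
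\begin{equation}\label{eq:conditions}
v_{S_F,\nu_F}(s)\ge m(1-\delta_F)
\end{equation}
for all $F\in\mathcal F$.

There are only finitely many possibilities for the pair $(S_F,\delta_F)$. For each of them, the set of vectors $\nu_F$ which occur has finitely many minimal elements, by Dickson's lemma. By (V1), there are therefore $F_1,\dots,F_p\in\mathcal F$, independent of $m$, such that \eqref{eq:conditions} for these divisors implies \eqref{eq:conditions} for every $F\in\mathcal F$. Using (V2), write $v_{S_{F_i},\nu_{F_i}}=e_i\ord_{E_i}$.

Let $\pi\colon Y'\to Y$ be a log resolution of $(Y,D)$ on which all the $E_i$ are divisors, and let $D'$ be the sum of $\pi_*^{-1}D$ and of all $\pi$-exceptional prime divisors. The divisor $K_{Y'}+D'-\pi^*(K_Y+D)$ is effective and exceptional, so
$$H^0(Y',m(K_{Y'}+D'))=H^0(Y,m(K_Y+D)).$$
By (V2), each $E_i$ is a component of $D'$ and has coefficient zero in $K_{Y'}+D'-\pi^*(K_Y+D)$. Set
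$$\Theta=D'-\sum_{E\in\{E_1,\dots,E_p\}}\Big(\max_{i\,:\,E_i=E}\frac{1-\delta_{F_i}}{e_i}\Big)E.$$
This is a simple normal crossing $\Q$-divisor with coefficients in $[0,1]$. The conditions \eqref{eq:conditions} for $F_1,\dots,F_p$ say precisely that
$$R_m=H^0\big(Y',\lfloor m(K_{Y'}+\Theta)\rfloor\big)\qquad\text{for all }m\ge1.$$
This proves (ii) for the model $Y'$. Part (i) holds for every model, by Lemma \ref{l_model} and Theorem \ref{t_sobolev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
Since $[\omega]$ is integral, there is a Hermitian holomorphic line bundle $L$ with $c_1(L)=\omega$. It is admissible. By Lemma \ref{l_jets}(i) with $\varphi=0$, the moderate sections of $K_X\otimes L^k$ define a map of rank $n$ for $k\gg0$. The theorem now follows from Theorems \ref{t_alg} and \ref{t_lc}.
\end{proof}

\section{Compactification}\label{s_comp}

\begin{proof}[Proof of Theorem \ref{t_comp}]
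We take $\Delta=0$. The bundle $K_X$ is admissible and positive, so Theorem \ref{t_alg} applies by Lemma \ref{l_jets}(i). Let $(Y,\Theta)$ be the pair constructed in its proof. Then $K_Y+\Theta$ is big, and its section ring is finitely generated by Theorem \ref{t_lc}. Thus $Z$ is the log canonical model of $(Y,\Theta)$. It is a normal projective variety with function field $\K$. If $D_Z$ is the pushforward of $\Theta$, then $(Z,D_Z)$ is log canonical, $K_Z+D_Z$ is ample, and
$$\Rmg(X,K_X)=R(Z,K_Z+D_Z).$$
Set $U=Z_{\mathrm{reg}}\setminus\Supp D_Z$. Fix $m$ such that $m(K_Z+D_Z)$ is a very ample Cartier divisor and $R_m$ generates $\bigoplus_kR_{km}$.

\smallskip
\noindent\emph{Step 1.} We show that $X$ is an open subset of $U$. By Lemma \ref{l_jets}(i), for any two points of $X$ the space $R_{km}$ generates $1$-jets at both points when $k\gg0$. Since $R_{km}$ is spanned by products of elements of $R_m$, the space $R_m$ defines an injective holomorphic map $X\to Z$. As $Z$ is normal of dimension $n$, this map is an open embedding. Its image misses $\Supp D_Z$, because a general element of $R_m$ has a pole along every component of $D_Z$. So $X\subseteq U$, and $X$ has full measure in $U$ by Theorem \ref{t_sobolev}.

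Suppose that a component of $D_Z$ has coefficient less than one. Then it is one of the divisors $E_i$ in the proof of Theorem \ref{t_alg}. As $\ord_{F_i}=e_i\ord_{E_i}$ on $\K$, it contains $F_i\subseteq X$, which is impossible. Hence $D_Z$ is reduced.

Assume for a contradiction that there is a point $z\in U\setminus X$. Choose $t_0,\dots,t_n\in R_m$ such that $t_0(z)\ne0$ and the functions $z_i=t_i/t_0$ are coordinates centred at $z$. Let $P$ be a ball about $z$ in these coordinates, such that the closure of $2P$ lies in $U\cap\{t_0\ne0\}$.

\smallskip
\noindent\emph{Step 2.} We show that $dV\le C\,d\lambda$ on $X\cap P$. Fix $x\in X\cap P$, and let $s_k\in R_k$ be the sections given by Lemma \ref{l_jets}(ii). By H\"older's inequality,
$$\limsup_{k\to\infty}\int_X|s_k|^{2/k}dV\le\vol(X).$$
Each $s_k$ is holomorphic on $U$. Write $s_k=a_k(dz_1\wedge\dots\wedge dz_n)^k$ on $2P$. Since $|s_k(x)|=1$, the function $|a_k|^{2/k}$ is plurisubharmonic and $X$ has full measure, we have
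$$\frac{dV}{d\lambda}(x)=|a_k(x)|^{2/k}\le C\int_{2P}|a_k|^{2/k}d\lambda\le C\int_X|s_k|^{2/k}dV,$$
where $C$ depends only on $P$. Letting $k\to\infty$ proves the claim. In particular, $|t_0|\ge C^{-1}$ on $X\cap P$.

\smallskip
\noindent\emph{Step 3.} We show that $\omega\le e^{C\rho}\omega_0$ on $X\cap P$, where $\omega_0$ is the Euclidean metric. Consider the holomorphic sections $\eta_i=t_0^2\,d(t_i/t_0)$ of $\Omega_X^1\otimes K_X^{2m}$. If $\beta$ is the pullback of the Fubini--Study form by $(t_0:\dots:t_n)$, then
$$|\eta_i|^2dV\le C\Big(\sum|t_j|^2\Big)^2\beta\wedge\omega^{n-1}.$$
So $\eta_i$ is moderate by Lemmas \ref{l_bezout}(i) and \ref{l_pointwise}. By Step 2 we get $|dz_i|\le e^{C\rho}$ on $X\cap P$. Hence all eigenvalues of $\omega$ with respect to $\omega_0$ are at least $e^{-C\rho}$. Their product is bounded by Step 2, so each of them is at most $e^{C\rho}$.

\smallskip
\noindent\emph{Step 4.} By Step 3 there is $b>0$ such that the Euclidean gradient of $e^{-b\rho}$ is bounded on $X\cap P$. Given $y\in X\cap P$, follow the segment from $y$ to $z$ until it first leaves $X$. As $\rho$ is proper on $X$, the function $e^{-b\rho}$ tends to zero at that point. Therefore
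$$e^{-b\rho(y)}\le C\max_i|z_i(y)|.$$
Take a model which agrees, over a neighbourhood of $z$, with the blow-up of $Z$ at $z$. On a small polydisc in its chart $(z_1,z_2/z_1,\dots,z_n/z_1)$, we have $e^{-b\rho}\le C|z_1|$ almost everywhere. Thus $|z_1|^{-4}e^{-4b\rho}$ is bounded there, contradicting Corollary \ref{c_trudinger}. Hence $X=U$.
\end{proof}

\end{document}
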